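\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\renewcommand\k{\mathbf{k}}
\newcommand\x{\mathbf{x}}
\newcommand\m{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\ov{\overline}
\newcommand\wt{\widetilde}
\newcommand\alg[1]{\langle #1\rangle}
\newcommand\Den{\mathrm{Den}}
\newcommand\Sh{\mathrm{Sh}}
\newcommand\rem{\medskip\noindent\textit{Remark.} }
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{context}[theorem]{Context}
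\numberwithin{equation}{section}

\begin{document}
\title[Artin Approximation is Ackermann-Complete]
{Artin Approximation in Henselian Local Rings\\ is Ackermann-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that deciding whether a polynomial system has a solution in the
Henselization of $\CC[x_1,\dots,x_n]_{(x_1,\dots,x_n)}$ is an
Ackermann-complete problem. The optimal bounds in Artin's strong approximation
theorem in $n$ variables lie at level $n+O(1)$ of the Ackermann hierarchy.
This theorem therefore has no primitive recursive bound and no proof in
primitive recursive arithmetic.
\end{abstract}
\maketitle

\noindent Key words: Henselian local ring, Henselization, algebraic power
series, Artin function, Ackermann function

\medskip\noindent MSC 2020: 13B40, 13J15, 03D15, 03B30

\section{Introduction}

We determine the cost of solving polynomial equations in the ring
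$\k\alg{\x}$ of algebraic power series in $\x=(x_1,\dots,x_n)$, which is the
Henselization of $\k[\x]_{(\x)}$. The field $\k$ always has characteristic
zero, and we use classical logic freely.

Alonso Garc\'{\i}a, Lombardi and Perdry \cite{ALP} constructed the
Henselization of a residually discrete local ring by explicit steps. One of
their motivations was computation with algebraic power series \cite{AMR}. They
asked for a constructive proof of the multivariate Hensel Lemma, and one was
given in \cite{ACL}. That lemma solves systems having a residually simple zero.

Arbitrary systems are governed by Artin's strong approximation theorem
\cite[Theorem 6.1]{Artin}. Let $\m=(\x)$. For a polynomial system $S$ and an
integer $i$, there is a least integer $\beta_S(i)$ such that every solution of
$S$ modulo $\m^{\beta_S(i)}$ agrees modulo $\m^i$ with an exact solution in
$\k\alg{\x}$. One calls $\beta_S$ the \emph{Artin function} of $S$. It has a
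recursive bound in terms of $i$ and the size of $S$ \cite{Lascar,BDLD}. Hence
one can decide whether a system with integer coefficients is solvable in
$\CC\alg{\x}$.

How large this bound has to be is a long-standing problem, surveyed in
\cite{Rond18}. In one variable, Artin functions have linear bounds
\cite{Greenberg}. Spivakovsky conjectured that this remains true in several
variables. Rond \cite{Rond05} refuted the conjecture with a quadratic lower
bound, which is the largest published lower bound that we know of. He also
obtained doubly exponential upper bounds for binomial systems \cite{Rond10}.
For general systems, Artin's proof proceeds by a double induction and gives
enormous bounds.

\medskip
We show that these bounds are essentially the true ones. Put $F_1(r)=2r$ and
$F_{j+1}(r)=F_j^{(r)}(r)$, where the exponent denotes iteration. Thus $F_2$ is
exponential, $F_3$ grows like a tower of exponentials, and $r\mapsto F_r(r)$ is
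a version of Ackermann's function. Our results are the following.

\begin{itemize}
\item For each $n\geq4$ there is a single polynomial $S$ over
$\Z[x_1,\dots,x_n]$ with
\[\beta_S(i)>F_{n-3}(i)\qquad\text{for all }i\geq 2.\]
Every system in $n$ variables satisfies $\beta_S(i)\leq F_{n+1}(i)$ for large
$i$ (Theorem~\ref{thmArtin}).
\item Solvability in $\CC\alg{\x}$, or equivalently in $\CC[[\x]]$, is an
Ackermann-complete problem when $n$ is part of the input. In particular it is
decidable, but by no primitive recursive algorithm (Theorem~\ref{thmAck}).
\item The degree of the simplest algebraic solution has no primitive recursive
bound. The strong approximation theorem cannot be proved in primitive
recursive arithmetic, nor in $\mathsf{WKL}_0$ (Corollaries \ref{corDegree}
and~\ref{corLogic}).
\end{itemize}

The upper bounds come from Artin's argument, with control of the degrees. The
new part of the paper is the lower bound. Its core is Theorem~\ref{onestep}:
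at the price of \emph{one} new variable, one system can express a chain of $N$
applications of a given system, where $N$ is the order of one of its own
unknowns. The output of the chain can prescribe the length of another chain,
so the construction can be repeated.

Several ingredients have well-known ancestors. Valuations are compared by a
parity argument, as in the definability results of J.~Robinson and Ax
\cite{Ax}, and the resulting norm equation is solved by a formal
Fej\'er--Riesz factorization. The quartic equation of Section~\ref{secPairs}
is a homogeneous form of the twisted elliptic curve used by Denef
\cite{Denef}. The use of such curves to exclude points of indeterminacy is
close to the definition of $\k[[\x]]$ in its fraction field given in
\cite[Chapter 3]{JL}. Coding a computation by an interpolating polynomial and
its shift is standard for probabilistically checkable proofs \cite{BS}.
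Reaching Ackermann's function by nested nondeterministic iteration goes back to
the theory of Petri nets \cite{MM}.

We leave open the exact level between $n-3$ and $n+1$, and the case of positive
characteristic.

\medskip
Section~\ref{secPrelim} fixes the terminology. Section~\ref{secEq} studies two
equations that control orders of power series. We use them in
Section~\ref{secIter} to iterate Diophantine relations. Section~\ref{secUpper}
gives the upper bound, and Section~\ref{secMain} contains the main theorems.

\section{Power Series and Polynomial Systems}\label{secPrelim}

\subsection{Artin functions}

We view $\k\alg{\x}$ as a subring of $\k[[\x]]$. In both rings, $\m$ is the
maximal ideal and $\ord$ is the $\m$-adic order. A \emph{system in $n$
variables} is a finite subset $S$ of $\k[\x,Y_1,\dots,Y_m]$. The $Y_j$ are the
\emph{unknowns}, and the word \emph{variable} is kept for the $x_j$. Degrees
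are total degrees in $(\x,Y)$, unless we say otherwise.

\begin{defi}
For $i\geq1$, we let $\beta_S(i)$ be the least $b\geq1$ with the following
property. If $\hat y\in\k[[\x]]^m$ and $S(\hat y)\equiv0\bmod\m^b$, there is
$y\in\k\alg{\x}^m$ with $S(y)=0$ and $y\equiv\hat y\bmod\m^i$.
\end{defi}

Artin's theorem says that $\beta_S(i)$ is finite. It follows that formal
solutions can be approximated to any order by algebraic ones. So $S$ is
solvable in $\k\alg{\x}$ if and only if it is solvable in $\k[[\x]]$, and
allowing $y$ to be formal does not change $\beta_S$.

By the \emph{multivariate Hensel Lemma} we mean the following fact. Over a
Henselian local ring, a residual zero of $h$ polynomials in $h$ unknowns lifts
to a zero, provided that the Jacobian determinant is residually nonzero there.
The next lemma is a standard consequence.

\begin{lemma}[Newton--Tougeron]\label{tougeron}
Let $f=(f_1,\dots,f_h)$ be a system and $J$ an $h\times h$ minor of
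$\partial f/\partial Y$. Let $y'\in\k\alg{\x}^m$ satisfy
$f(y')\equiv0\bmod J(y')^2\m^c$, with $c\geq1$. Then $f$ has a zero
$y\in\k\alg{\x}^m$ with $y\equiv y'\bmod\m^c$.
\end{lemma}

\begin{proof}
Let $E$ be the submatrix defining $J$, evaluated at $y'$. Put $j=\det E$ and
$f(y')=j^2\varepsilon$, with $\varepsilon\equiv0\bmod\m^c$. If we add $jZ$ to
the $h$ corresponding coordinates of $y'$, the value of $f$ becomes
\[j^2\varepsilon+jEZ+j^2Q(Z)=jE\bigl(Z+\adj(E)(\varepsilon+Q(Z))\bigr),\]
where $Q$ has only terms of degree at least $2$. The last factor has a zero
$Z\equiv0\bmod\m$ by the multivariate Hensel Lemma. This zero satisfies
$\ord Z\geq\min(c,2\ord Z)$, so $\ord Z\geq c$.
\end{proof}

\subsection{Diophantine relations}

\begin{defi}
A \emph{Diophantine relation in $n$ variables} is a formula $\rho(U)$ of the
form
\[\exists W\quad S(\x,U,W)=0,\]
where $U$ and $W$ are tuples of unknowns and $S$ is a finite subset of
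$\Z[\x,U,W]$. All unknowns range over $\k[[x_1,\dots,x_n]]$.
\end{defi}

Conjunction and existential quantification preserve Diophantine relations. A
congruence modulo a finite list of elements is Diophantine. By adding unknowns
to $W$, we can always make $S$ of degree at most $2$ in the unknowns.

\subsection{The Ackermann hierarchy}

The functions $F_j$ of the introduction are defined for $r\geq1$. They are
increasing in $r$, nondecreasing in $j$, and $F_2(r)=r2^r$. A function is
\emph{elementary} if it can be computed in time bounded by a fixed iterate of
$F_2$.

The class \textsc{Ackermann} consists of the problems decidable in time
$F_r(r)$, where $r$ is a primitive recursive function of the input. A problem
in this class is \emph{Ackermann-complete} if every other one has a primitive
recursive many-one reduction to it. We need two hierarchy theorems, for which
we refer to \cite{Schmitz}. The class \textsc{Ackermann} contains problems that
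are not primitive recursive. The problems decidable in time $F_3(r)$, with $r$
an elementary function of the input, are not all elementary.

\section{Two Equations That Control Orders}\label{secEq}

\begin{context}\label{ctxB}
In Section~\ref{secEq}, $B=\k[[x_1,\dots,x_n]]$ with $n\geq2$, and $a,b$ are
two distinct variables among the $x_j$. We put $B_0=B/(a,b)$ and write
$\ord_{a,b}$ for the $(a,b)$-adic order.
\end{context}

The function $\ord_{a,b}$ is a valuation, and the corresponding initial forms
lie in $B_0[a,b]$.

\subsection{A norm equation}

\begin{defi}
For $f,d\in B$, we write $f\succeq_{a,b}d$ if there are $g,h\in B$ such that
\[d^2+af^2=g^2-(b^2-a^2)h^2.\]
\end{defi}

\begin{lemma}[context \ref{ctxB}]\label{norm}~
\begin{enumerate}
\item If $f\succeq_{a,b}d$, then $\ord_{a,b}f\geq\ord_{a,b}d$.
\item If $f\in(a,b)^N$, then $f\succeq_{a,b}a^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
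\emph{(1)} The form $b^2-a^2$ is not a square in the fraction field of
$B_0[a,b]$. So the initial forms of $g^2$ and $(b^2-a^2)h^2$ cannot cancel, and
the right-hand side has even or infinite order. If
$\ord_{a,b}f<\ord_{a,b}d$, the left-hand side has the odd order
$2\ord_{a,b}f+1$.

\emph{(2)} Write $f=a^N\varphi(b/a)$, with $\varphi\in B[T]$ of degree at most
$N$. We embed $B[T]$ in $B[U,U^{-1}]$ by $T=(U+U^{-1})/2$. Consider the map
\[E(U)\longmapsto E(U)E(U^{-1}).\]
It sends polynomials in $U$ of degree at most $2N$ to polynomials in $T$ of
degree at most $2N$. These form two free $B$-modules of rank $2N+1$. The map
sends $1$ to $1$, and its differential at $1$ is
$K\mapsto K(U)+K(U^{-1})$, which is bijective. The multivariate Hensel Lemma
therefore gives $E$ with
\[E(U)E(U^{-1})=1+a\varphi(T)^2.\]
The exponents of $U^{-N}E(U)$ lie between $-N$ and $N$. Separating its
symmetric and antisymmetric parts, we get
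\[U^{-N}E(U)=\gamma(T)+\tfrac12(U-U^{-1})\,\eta(T),\]
with $\deg\gamma\leq N$ and $\deg\eta\leq N-1$. Hence
$1+a\varphi^2=\gamma^2-(T^2-1)\eta^2$ in $B[T]$. We take
$g=a^N\gamma(b/a)$ and $h=a^{N-1}\eta(b/a)$.
\end{proof}

\subsection{A quartic equation}\label{secPairs}

A pair $P=(P_1,P_2)\in B^2$ is \emph{coprime} if every common divisor of $P_1$
and $P_2$ is a unit. We put
\[q(X,Z)=XZ(X^2-Z^2).\]
The following lemma is proved by Fermat's descent.

\begin{lemma}\label{fermat}
Let $\kappa$ be an algebraically closed field of characteristic zero, and let
$u,v$ be coprime nonunits of $\kappa[[\xi,\eta]]$. Let $\ell_1,\dots,\ell_4$ be
pairwise nonproportional binary linear forms over $\kappa$. Then
$\prod_i\ell_i(u,v)$ is not a square.
\end{lemma}

\begin{proof}
Take a counterexample with $\min(\ord u,\ord v)$ as small as possible. The four
factors are nonzero and pairwise coprime, and all units are squares. So each
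factor is a square. A linear change of $(u,v)$ preserves the minimum of the
orders. We may thus assume that the factors are $u$, $v$, $u-\alpha^2v$ and
$u-\gamma^2v$, where $\alpha^2$ and $\gamma^2$ are distinct and nonzero. Write
$u=u_1^2$ and $v=v_1^2$. Then
\[(u_1-\alpha v_1)(u_1+\alpha v_1)(u_1-\gamma v_1)(u_1+\gamma v_1)\]
is a square, and $(u_1,v_1)$ gives a smaller counterexample.
\end{proof}

\begin{proposition}[context \ref{ctxB}]\label{rigid}
Let $P$ be a coprime pair with $q(P)=q(a,b)e^2$ for some $e\in B$. Put
$N=\min(\ord_{a,b}P_1,\ord_{a,b}P_2)$.
\begin{enumerate}
\item Every prime ideal containing $P_1$ and $P_2$ contains $a$ and $b$.
\item If all variables other than $a$ are set equal to zero, then $P_1$ and
$P_2$ generate the ideal $(a^N)$ of $\k[[a]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $t=b/a$ and $B'=B[t]\simeq B[T]/(aT-b)$. We have $B'[1/a]=B[1/a]$ and
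$B'/aB'=B_0[t]$, so $B'$ is a regular domain. Let $u=P_1/a^N$ and $v=P_2/a^N$.
We claim that $u$ and $v$ generate the unit ideal of $B'$.

Otherwise let $\fp$ be a minimal prime over $(u,v)$. It is not $aB'$, by the
choice of $N$. It is no other prime of height at most one, since $P$ is
coprime. So $B'_\fp$ is a regular local ring of dimension two.

At most one of $t$, $1-t$, $1+t$ belongs to $\fp$. If one does, it is part of a
regular system of parameters, because $B'/(t-c)=B/(b-ca)$ is regular for
$c\in\k$. Complete $B'_\fp$, extend a coefficient field to its algebraic
closure $\kappa$, and adjoin a square root of this parameter if there is one.
We obtain an embedding of $B'_\fp$ in a ring $\kappa[[\xi,\eta]]$ in which
$t(1-t^2)$ is a square. There $u$ and $v$ generate a proper ideal of finite
colength, so they are coprime nonunits. But
\[q(u,v)=t(1-t^2)\,(a^{2-2N}e)^2\]
is a square in the fraction field of $\kappa[[\xi,\eta]]$, hence in this ring.
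This contradicts Lemma~\ref{fermat}, and the claim is proved.

Clearing denominators in the claim, we see that $(P_1,P_2)$ contains a power of
$a$. Since $q(P_2,P_1)=q(b,a)e^2$, it also contains a power of $b$. This gives
(1). For (2), apply to the claim the morphism $B'\to\k[[a]]$ that kills $t$ and
all variables other than~$a$.
\end{proof}

\subsection{Solutions of large degree}

The duplication formula on the curve $y^2=x^3-x$ suggests the map
\[\lambda(X,Z)=\bigl((X^2+Z^2)^2,\ 4q(X,Z)\bigr).\]
The sum and the difference of its two components are $(X^2\pm2XZ-Z^2)^2$.
Consequently $q(\lambda(X,Z))$ is the product of $q(X,Z)$ and a square of
$\Z[X,Z]$. Over a field of characteristic zero, the only common zero of the two
components is $(0,0)$.

For $N=4^j$ we put $\pi_N=\lambda^{(j)}(X,Z)$. The preceding observations give
the next lemma, by induction on~$j$.

\begin{lemma}\label{lattes}
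The pair $\pi_N$ consists of two forms of degree $N$ with integer coefficients
and nonzero resultant. Moreover $q(\pi_N)$ is the product of $q(X,Z)$ and a
square of $\Z[X,Z]$.
\end{lemma}

When $\pi_N$ is used as a pair of power series without arguments, it stands for
$\pi_N(x_1,x_2)$. This pair will represent the integer $N$.

\begin{defi}
A pair $P\in B^2$ is \emph{admissible} if its image in
$\k[[x_1,x_2]]=B/(x_3,\dots,x_n)$ is coprime.
\end{defi}

\begin{lemma}\label{admissible}~
\begin{enumerate}
\item An admissible pair is coprime. In particular $(0,0)$ is not admissible.
\item If $P$ is admissible, so is $\lambda(P)$.
\item If $P\equiv\pi_N\bmod\m^{N+1}$, then $P$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), a nonunit of $B$ maps to a nonunit of $\k[[x_1,x_2]]$. For (2), a
prime ideal containing both components of $\lambda(P)$ contains both components
of $P$. In (3), the images of $P_1$ and $P_2$ in $\k[[x_1,x_2]]$ have coprime
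initial forms.
\end{proof}

\section{Iteration of a Diophantine Relation}\label{secIter}

\begin{context}\label{ctxA}
In Sections \ref{secDen} to \ref{secOne}, $A=\k[[x_1,\dots,x_n]]$ with
$n\geq4$, and $B=A[[z]]$ with $z=x_{n+1}$. We put $s=x_3$ and $w=x_4$, and we
write $A=\ov A[[s,w]]$. The substitution $z=ts$ embeds $B$ in the domain
\[C=\ov A[t][[s,w]].\]
We denote by $f\mapsto\ov f$ the reduction $C\to\ov A[t]$ modulo $(s,w)$. It
maps $A$ and $B$ onto $\ov A$.
\end{context}

An element of $C$ can be evaluated at $t=\tau$ for any $\tau\in A$. This
defines a morphism of $A$-algebras $C\to A$.

We shall represent a polynomial $\varphi\in A[t]$ of degree at most $N$ by the
element $s^N\varphi(z/s)$ of $B$. The first task is to obtain, from an
admissible pair, an element that can play the role of $s^N$.

\subsection{Denominators}\label{secDen}

\begin{defi}
An element $d\in B$ is a \emph{denominator of degree $N$} if it belongs to
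$(s,z)^N\cap(s,w)^N$ and the monomial $s^N$ occurs in it.
\end{defi}

In this case $\ord d=\ord_{s,z}d=\ord_{s,w}d=N$.

We define a Diophantine relation $\Den(P,d)$ in $n+1$ variables. It asserts the
existence of pairs $Q,R$ and of elements $e_0,e_1,e_2,g_1,\dots,g_4$ such that
\begin{gather}
q(P)=q(x_1,x_2)e_0^2,\quad q(Q)=q(s,z)e_1^2,\quad q(R)=q(s,w)e_2^2,
\label{d1}\\
Q\equiv P\bmod(s-x_1,z-x_2),\qquad R\equiv Q\bmod(w-z),\label{d2}\\
d^2=g_1Q_1+g_2Q_2,\qquad g_1\succeq_{s,z}d,\qquad g_2\succeq_{s,z}d,
\label{d3}\\
d^2=g_3R_1+g_4R_2,\qquad g_3\succeq_{s,w}d,\qquad g_4\succeq_{s,w}d,
\label{d4}\\
Q_1\equiv Q_2\equiv0\bmod(d,z).\label{d5}
\end{gather}

\begin{proposition}[context \ref{ctxA}]\label{denominator}~
\begin{enumerate}
\item If $P$ is admissible and $\Den(P,d)$ holds, then $d$ is a denominator of
some degree.
\item If $N$ is a power of $4$, then $\Den(\pi_N,s^N)$ holds.
\end{enumerate}
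\end{proposition}

\begin{proof}
\emph{(1)} The pair $P$ is coprime, so Proposition~\ref{rigid} applies to it.
Suppose that a nonunit $f$ divides $Q_1$ and $Q_2$. A minimal prime over
$(f,s-x_1,z-x_2)$ has height at most $3$. By \eqref{d2} it contains $P_1$ and
$P_2$. It therefore contains $x_1$ and $x_2$, and then $s$ and $z$, which is
impossible. So $Q$ is coprime.

Similarly, if a nonunit $f$ divided $R_1$ and $R_2$, a minimal prime over
$(f,w-z)$ would contain $Q_1$ and $Q_2$, hence $s$, $z$ and $w$. So $R$ is
coprime as well.

Let $N=\min_i\ord_{s,z}Q_i$ and $N'=\min_i\ord_{s,w}R_i$. Set all variables
other than $s$ equal to zero. The pairs $Q$ and $R$ become equal, by
\eqref{d2}. By Proposition~\ref{rigid}~(2) they generate $(s^N)$ and
$(s^{N'})$ respectively, so $N=N'$. By \eqref{d5}, the image of $d$ in
$\k[[s]]$ has order at most $N$. In particular $d\neq0$.

Now \eqref{d3} and Lemma~\ref{norm}~(1) give
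$2\ord_{s,z}d\geq\ord_{s,z}d+N$, so $d\in(s,z)^N$. In the same way \eqref{d4}
gives $d\in(s,w)^N$. The image of $d$ in $\k[[s]]$ thus has order exactly~$N$.

\emph{(2)} Take $Q=\pi_N(s,z)$ and $R=\pi_N(s,w)$. Conditions \eqref{d2} and
\eqref{d5} are clear, and \eqref{d1} follows from Lemma~\ref{lattes}. Since the
resultant of $\pi_N$ is nonzero, we have $s^{2N}=g_1Q_1+g_2Q_2$ for some forms
$g_1,g_2\in\Q[s,z]$ of degree $N$. Then \eqref{d3} holds by
Lemma~\ref{norm}~(2). Replacing $z$ by $w$ gives \eqref{d4}.
\end{proof}

\subsection{Polynomials and their shifts}

We let $\Sh(d,f,g)$ be the Diophantine relation asserting that there is $h$
with
\[h\succeq_{s,w}d,\qquad h\equiv f\bmod(w-z),\qquad
h\equiv g\bmod(w-z-s).\]

\begin{lemma}[context \ref{ctxA}]\label{shift}
Let $d$ be a denominator of degree $N$.
\begin{enumerate}
\item If $f\succeq_{s,z}d$, then $f/d\in C$, and $\ov{f/d}\in\ov A[t]$ has
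degree at most $N$.
\item If $f\succeq_{s,z}d$, $g\succeq_{s,z}d$ and $\Sh(d,f,g)$, then
$\ov{g/d}\,(t)=\ov{f/d}\,(t+1)$.
\item Let $d=s^N$ and let $\varphi\in A[t]$ have degree at most $N$. Then
$f=d\,\varphi(t)$ and $g=d\,\varphi(t+1)$ belong to $B$ and satisfy the three
hypotheses of~(2).
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in B=\ov A[[s,z,w]]$, let $f_N$ be its homogeneous component of degree
$N$ in $(s,z,w)$. If $f\in(s,z)^N$, then $f_N$ is a form in $s$ and $z$ only.
In this case $f/s^N$ lies in $C$, and its reduction is $f_N(1,t)$. If
$f\in(s,w)^N$, then $f_N$ is a form in $s$ and $w$ only.

Hence $d_N=cs^N$ with $c\in\ov A$, and $c$ is a unit because $s^N$ occurs in
$d$. So $d/s^N$ is a unit of $C$. If $f\succeq_{s,z}d$, then $f\in(s,z)^N$, and
therefore $f/d\in C$ with $\ov{f/d}=c^{-1}f_N(1,t)$. This is (1).

In (2) we have $h\in(s,w)^N$. A congruence modulo a linear form passes to
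homogeneous components. Thus $f_N(1,t)=h_N(1,t)$ and $g_N(1,t)=h_N(1,t+1)$.

For (3), take $h=s^N\varphi(w/s)$ and use Lemma~\ref{norm}~(2).
\end{proof}

\subsection{One step}\label{secOne}

Let $\rho(U,V)$ be a Diophantine relation in $n$ variables, where the tuples $U$
and $V$ have the same length. Write it as $\exists W\ S(\x,U,V,W)=0$, with $S$
of degree at most $2$ in the unknowns. We define a Diophantine relation
$\rho^*(P,U,V)$ in $n+1$ variables.

Its auxiliary unknowns are two elements $d$ and $\nu$, together with the
following ones, which we call \emph{numerators}:
\begin{itemize}
\item elements $\theta$, $\theta^+$, $\theta'$, and an element $r_G$ for each
$G\in S$;
\item tuples $f$, $f^+$, $f'$, $f''$ of the length of $U$;
\item a tuple $g$ of the length of $W$.
\end{itemize}
We require $\Den(P,d)$, and $u\succeq_{s,z}d$ for every entry $u$ of a
numerator. We require $\Sh(d,\theta,\theta^+)$ and, entry by entry,
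$\Sh(d,f,f^+)$. Finally, writing $\wt u=u/d$ and $t=z/s$, we require
\begin{gather}
(t+1-\nu)\,\wt\theta^+=(t+1)\,\wt\theta,\qquad
\wt\theta=1+(t-\nu)\,\wt\theta',\label{i1}\\
\wt f=U+t\,\wt f',\qquad \wt f=V+(t-\nu)\,\wt f'',\label{i2}\\
G(\x,\wt f,\wt f^+,\wt g)=\wt\theta\;\wt r_G\qquad(G\in S).\label{i3}
\end{gather}
These equations are understood to be multiplied by $sd^2$, which turns them
into polynomial equations with integer coefficients.

\begin{theorem}[context \ref{ctxA}]\label{onestep}~
\begin{enumerate}
\item Assume that $\rho^*(P,U,V)$ holds in $B$ and that $P$ is admissible. Then
there are $l\geq0$ and tuples $c_0,\dots,c_l$ over $\ov A$, with $c_0=\ov U$
and $c_l=\ov V$, having the following property. For each $i<l$ there are tuples
$u_i,v_i$ over $A$ such that
\[\rho(u_i,v_i)\text{ holds in }A,\qquad \ov{u_i}=c_i,\qquad
\ov{v_i}=c_{i+1}.\]
Moreover the auxiliary unknown $d$ is nonzero, and $\ord d\geq l$.
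\item Let $N$ be a power of $4$ and $l\leq N$. Let $u_0,\dots,u_l$ be tuples
over $A$ such that $\rho(u_i,u_{i+1})$ holds in $A$ for $i<l$. Then
$\rho^*(\pi_N,u_0,u_l)$ holds in~$B$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{(1)} By Proposition~\ref{denominator}, $d$ is a denominator of some
degree $N=\ord d$. By Lemma~\ref{shift}, the equations \eqref{i1} to \eqref{i3}
hold in $C$. Let $\Theta\in\ov A[t]$ be the reduction of $\wt\theta$. From
\eqref{i1} and Lemma~\ref{shift}~(2) we get
\[(t+1-\ov\nu)\,\Theta(t+1)=(t+1)\,\Theta(t),\qquad\Theta(\ov\nu)=1.\]
So $\Theta$ is nonzero. Let $l\leq N$ be its degree. Comparing the coefficients
of $t^l$ in the first identity gives $\ov\nu=l$. The polynomial $\binom tl$
satisfies the same two identities. The rational function $\Theta/\binom tl$ is
then invariant under $t\mapsto t+1$, hence constant, and so
\[\Theta=\binom tl.\]

For $0\leq i<l$, the integer $i$ is a root of $\Theta$ at which the derivative
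is a nonzero rational number. Newton's iteration converges for the
$(s,w)$-adic topology, and gives $\tau_i\in A$ with $\ov{\tau_i}=i$ and
$\wt\theta(\tau_i)=0$. Put $u_i=\wt f(\tau_i)$ and $v_i=\wt f^+(\tau_i)$.
Evaluating \eqref{i3} at $\tau_i$, we see that $\rho(u_i,v_i)$ holds in $A$.

For $0\leq i\leq l$, let $c_i$ be the value at $i$ of the reduction of $\wt f$.
We have $\ov{u_i}=c_i$, and $\ov{v_i}=c_{i+1}$ by Lemma~\ref{shift}~(2).
Finally \eqref{i2} gives $c_0=\ov U$ and $c_l=\ov V$.

\emph{(2)} Take $d=s^N$, $\nu=l$ and $\wt\theta=\binom tl$. For $i<l$, choose
$W_i$ over $A$ with $S(\x,u_i,u_{i+1},W_i)=0$. Since $\Q\subseteq A$, Lagrange
interpolation gives tuples $\wt f$ and $\wt g$ over $A[t]$, of degree at most
$l$, with
\[\wt f(i)=u_i\quad(0\leq i\leq l),\qquad \wt g(i)=W_i\quad(0\leq i<l).\]
Put $\wt f^+(t)=\wt f(t+1)$ and $\wt\theta^+(t)=\wt\theta(t+1)$. The left-hand
side of \eqref{i3} has degree at most $2l$ in $t$ and vanishes at
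$0,\dots,l-1$. It is therefore divisible by $\wt\theta$, with a quotient
$\wt r_G$ of degree at most $l$. We obtain $\wt\theta'$, $\wt f'$ and $\wt f''$
by division too. Multiplying all these polynomials by $s^N$ gives the
numerators. The remaining conditions follow from
Proposition~\ref{denominator}~(2) and Lemma~\ref{shift}~(3).
\end{proof}

\rem Consecutive steps of the chain are linked only modulo $(s,w)$, but each
step is an exact solution in the whole ring $A$. So $\rho$ may itself use $s$
and $w$. This is why an iteration costs only the variable~$z$.

\subsection{An inductive definition}

For $j\geq1$ we define a Diophantine relation $\rho_j(P,P')$ between pairs, in
$j+3$ variables, by
\[\rho_1(P,P'):\ P'=\lambda(P),\qquad\qquad
\rho_{j+1}(P,P'):\ \rho_j^*(P,P,P').\]
These formulas do not depend on $\k$. We also define functions from powers of
$4$ to powers of $4$ by
\[H_1(N)=4N,\qquad H_{j+1}(N)=H_j^{(N)}(N).\]
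An induction on $j$ shows that $H_j(N)\geq F_j(N)$.

\begin{proposition}\label{levels}
The following hold in $\k[[x_1,\dots,x_{j+3}]]$.
\begin{enumerate}
\item If $\rho_j(P,P')$ holds and $P$ is admissible, then $P'$ is admissible.
\item If $N$ is a power of $4$, then $\rho_j(\pi_N,\pi_{H_j(N)})$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
For $j=1$, use Lemma~\ref{admissible}~(2) and the definition of $\pi_N$. Assume
both statements for $j$.

Admissibility depends only on the reduction modulo $(s,w,z)$. It therefore
passes from $c_i$ to $c_{i+1}$ along the chain of Theorem~\ref{onestep}~(1).
This proves (1) for $j+1$. To prove (2), apply Theorem~\ref{onestep}~(2) with
$l=N$ and $u_i=\pi_{N_i}$, where $N_i=H_j^{(i)}(N)$.
\end{proof}

\section{An Upper Bound for Artin Functions}\label{secUpper}

In this section we follow Artin's proof \cite[Sections 5 and 6]{Artin} and keep
track of the bounds. Let $\beta_n(r)$ be the supremum of $\beta_S(r)$ over all
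systems in $n$ variables that have at most $r$ unknowns and degree at most $r$.
When $n=0$ we have $\m=0$, so $\beta_0(r)=1$.

\begin{context}\label{ctxU}
In Sections \ref{secWei} and \ref{secDim}, $n\geq1$ and the function
$\beta_{n-1}$ is assumed to be finite. We put
\[L(M)=3M\,\beta_{n-1}(2M^2),\qquad \Psi(M)=M\,L(M).\]
\end{context}

\subsection{Elimination of a variable}\label{secWei}

\begin{lemma}[context \ref{ctxU}]\label{weierstrass}
Let $f=(f_1,\dots,f_h)$ be a system with $m\geq1$ unknowns, and $J$ an
$h\times h$ minor of $\partial f/\partial Y$. Assume that $m+1$ and the degrees
of $J^2,f_1,\dots,f_h$ are at most $M$. Let $\hat y\in\k[[\x]]^m$ satisfy
\[\ord J(\hat y)<M,\qquad f(\hat y)\equiv0\bmod\m^{L(M)}.\]
Then $f$ has a zero $y\in\k\alg{\x}^m$ with $y\equiv\hat y\bmod\m^M$.
\end{lemma}

\begin{proof}
Put $e=\ord J(\hat y)$. It is enough to find $y'\in\k\alg{\x}^m$ such that
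$y'\equiv\hat y\bmod\m^{3M}$ and $J(y')^2$ divides each $f_l(y')$. Indeed the
quotients then have order at least $3M-2e\geq M$, and Lemma~\ref{tougeron}
applies. If $e=0$, a truncation of $\hat y$ will do. Assume $e>0$.

Let $\x'=(x_1,\dots,x_{n-1})$ and $\m'=(\x')$. After a linear change of the
variables, Weierstrass preparation shows that $J(\hat y)^2$ is associated to a
distinguished polynomial $\hat\omega\in\k[[\x']][x_n]$ of degree $2e$.
Weierstrass division gives
\[\hat\omega=x_n^{2e}+\sum_{p<2e}\hat v_px_n^p,\qquad
\hat y_j=\hat\omega\,\hat q_j+\sum_{p<2e}\hat u_{jp}x_n^p.\]

Introduce unknowns $V_p$ and $U_{jp}$. In $J^2$ and in each $f_l$, substitute
$\sum_pU_{jp}x_n^p$ for $Y_j$, and take the remainder modulo
$x_n^{2e}+\sum_pV_px_n^p$. The coefficients of these remainders form a system
$S'$ in the variables $\x'$. It has $2e(m+1)\leq2M^2$ unknowns. The division
does not raise total degrees, so $S'$ has degree at most $2eM\leq2M^2$.

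The ring $R=\k[[\x]]/(\hat\omega)$ is free over $\k[[\x']]$, with basis
$1,x_n,\dots,x_n^{2e-1}$, and $\m^{2e}R\subseteq\m'R$. The values
$S'(\hat u,\hat v)$ are the coordinates of the images of $J(\hat y)^2$ and of
the $f_l(\hat y)$ in $R$. Since $L(M)\geq2e\,\beta_{n-1}(2M^2)$, they all have
$\m'$-adic order at least $\beta_{n-1}(2M^2)$. As $2M^2\geq3M$, the system $S'$
has a solution $(u,v)$ in $\k\alg{\x'}$ that agrees with $(\hat u,\hat v)$
modulo $\m'^{3M}$.

Let $q_j$ be a polynomial congruent to $\hat q_j$ modulo $\m^{3M}$, and put
\[\omega=x_n^{2e}+\sum_pv_px_n^p,\qquad y'_j=\omega q_j+\sum_pu_{jp}x_n^p.\]
Then $y'\equiv\hat y\bmod\m^{3M}$, and $\omega$ divides $J(y')^2$ and the
$f_l(y')$. Both $\omega$ and $J(y')^2$ have order $2e$, so they are associated.
\end{proof}

\subsection{Induction on the dimension}\label{secDim}

We use three classical bounds. Let $V$ be the zero set, in affine $\nu$-space
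over an algebraic closure of $\k$, of polynomials over $\k$ of degree at most
$d$, where $d\geq3$ and $\nu\geq2$. By a \emph{component} we mean a
$\k$-irreducible component.
\begin{itemize}
\item[(B1)] The degrees of the components of $V$ add up to at most $d^\nu$
\cite{Heintz}.
\item[(B2)] A component of degree $e$ is the zero set of polynomials over $\k$
of degree at most $e$. The closure of its image under a linear projection has
degree at most $e$ \cite{Heintz}.
\item[(B3)] If a polynomial vanishes on $V$, its $d^\nu$-th power lies in the
ideal generated by the given equations \cite{Kollar,Jelonek}.
\end{itemize}

\begin{proposition}[context \ref{ctxU}]\label{dimension}
Let $r\geq\max(n,3)$, $\nu=n+r$ and $D=r^{(2\nu^2)^{\nu+1}}$. Let $S$ be a
system in $n$ variables, with at most $r$ unknowns and of degree at most $r$.
Then
\[\beta_S(i)\leq\Psi^{(\nu+1)}(\max(i,D))\qquad\text{for all }i.\]
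\end{proposition}

\begin{proof}
We may assume that there are exactly $r$ unknowns, so that zero sets lie in
$\nu$-space. Fix $i$, and put $d_p=r^{(2\nu^2)^p}$ and
$M_\delta=\Psi^{(\delta)}(\max(i,D))$. We prove the following statement by
induction on $\delta\leq\nu+1$:

\smallskip
\emph{if $S$ has degree at most $d_{\nu+1-\delta}$ and its zero set $V$ has
dimension less than $\delta$, then $\beta_S(i)\leq M_\delta$.}

\smallskip\noindent
The case $\delta=\nu+1$ is the proposition. If $\delta=0$, then $S$ generates
the unit ideal, and it has no solution modulo $\m$.

To pass from $\delta$ to $\delta+1$, put $d=d_{\nu-\delta}$, $M=M_\delta$ and
$L=L(M)$. Note that $d^{2\nu^2}\leq D\leq M$. Let $\hat y$ be a solution of $S$
modulo $\m^{ML}$. For each component $W$ of $V$, let $S_W$ be a basis of the
space of polynomials of degree at most $d^\nu$ vanishing on $W$. By (B1) and
(B2), its zero set is $W$.

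For some $W$ we have $S_W(\hat y)\equiv0\bmod\m^L$. Otherwise, choose in each
$S_W$ a polynomial whose value at $\hat y$ has order less than $L$. The
$d^\nu$-th power of their product lies in the ideal $(S)$, by (B3). Its value
at $\hat y$ has order less than $d^{2\nu}L\leq ML$, a contradiction. We fix such
a $W$ and let $h$ be its codimension. If $h=0$, all equations of $S$ are zero
and there is nothing to prove.

Choose $\nu-h$ of the coordinates $(\x,Y)$ forming a transcendence basis of
$\k(W)$, and call the others $T_1,\dots,T_h$. Let $f_l$ be the irreducible
polynomial relating $T_l$ to this basis. Its degree is at most $d^\nu$, by
(B2). The product $\Delta=\prod_l\partial f_l/\partial T_l$ is an $h\times h$
minor of $\partial f/\partial(\x,Y)$, and it does not vanish identically on
$W$. So $W$ is a component of the zero set of $f=(f_1,\dots,f_h)$. By (B1) and
(B2), there is a polynomial $g$ of degree at most $d^{\nu^2}$ that vanishes on
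all the other components of this zero set, but not on $W$.

Suppose first that $(g\Delta)(\hat y)\in\m^M$. The system
$S_W\cup\{g\Delta\}$ has degree at most $d^{2\nu^2}=d_{\nu+1-\delta}$, and its
zero set has dimension less than $\delta$. By induction it has an algebraic
solution congruent to $\hat y$ modulo $\m^i$. By the Nullstellensatz, this is
also a solution of $S$.

In the other case, $g(\hat y)$ and $\Delta(\hat y)$ have order less than $M$.
Differentiate the congruence $f(\x,\hat y)\equiv0\bmod\m^L$. At $\hat y$, each
column $\partial f/\partial x_j$ is seen to be a linear combination of the
columns $\partial f/\partial Y_p$, modulo $\m^{L-1}$. As $L-1\geq M$, some
$h\times h$ minor $J$ of $\partial f/\partial Y$ satisfies
$\ord J(\hat y)<M$. Also $\deg J^2\leq2\nu d^\nu\leq M$.
Lemma~\ref{weierstrass} now gives an algebraic zero $y$ of $f$ with
$y\equiv\hat y\bmod\m^M$. In particular $g(y)\neq0$. For $G\in S$, a power of
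$gG$ lies in the ideal $(f)$. Hence $G(y)=0$.
\end{proof}

\subsection{Induction on the number of variables}

\begin{theorem}\label{upper}
There is an absolute constant $c$ with the following property. Let $S$ be a
system in $n\geq1$ variables, with at most $r$ unknowns and of degree at most
$r$, where $r\geq\max(n,c)$. Then
\begin{enumerate}
\item $\beta_S(r)\leq F_{n+2}(r)$;
\item $\beta_S(i)\leq F_{n+1}(i)$ for all sufficiently large $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
In Proposition~\ref{dimension} we have $\nu\leq2r$. So we can choose an absolute
constant $c\geq7$ such that $(3D)^{2^{\nu+1}}\leq F_2^{(c)}(r)$ always holds.
We show by induction on $n$ that
\begin{equation}\label{betan}
\beta_n(r)\leq F_{n+1}^{(c)}(r)\qquad\text{for }r\geq\max(n,3).
\end{equation}
This implies (1), and we obtain (2) on the way.

If $n=1$, then $\Psi(M)=3M^2$, so
$\beta_S(i)\leq(3\max(i,D))^{2^{\nu+1}}$. This gives \eqref{betan} and~(2).

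Let $n\geq2$ and $M\geq\max(n,3)$. We have $2M^2\leq F_n(M)$. So
$T=F_n^{(c+1)}(M)$ is at least $3M^2$ and, by induction, at least
$\beta_{n-1}(2M^2)$. Hence $\Psi(M)\leq T^2\leq F_n^{(c+2)}(M)$, and
Proposition~\ref{dimension} gives
\[\beta_S(i)\leq F_n^{((c+2)(2r+1))}(\max(i,D)).\]
For large $i$ this is at most $F_n^{(i)}(i)=F_{n+1}(i)$, which is (2). Now take
$i=r$. Since $D\leq F_n^{(c)}(r)$ and $(c+2)(2r+2)\leq2^{c-1}r$, we get
\[\beta_n(r)\leq F_n^{((c+2)(2r+2))}(r)\leq F_{n+1}(2^{c-1}r)
\leq F_{n+1}^{(c)}(r).\qedhere\]
\end{proof}

\section{Main Theorems}\label{secMain}

\subsection{Growth of Artin functions}

\begin{theorem}\label{thmArtin}
Let $n\geq4$. There is a polynomial $S\in\Z[x_1,\dots,x_n,Y]$ such that, over
every field of characteristic zero,
\[\beta_S(i)>F_{n-3}(i)\qquad\text{for all }i\geq2.\]
Every system in $n$ variables has an Artin function eventually bounded by
$F_{n+1}$.
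\end{theorem}

\begin{proof}
The second assertion is Theorem~\ref{upper}~(2). For the first one, put
$j=n-3$. Consider the system made of the equations of $\rho_j(\lambda(P),P')$
and of $P'=(0,0)$. Its unknowns are $P$, $P'$ and the auxiliary unknowns
of~$\rho_j$.

Given $i\geq2$, let $N$ be the power of $4$ with $N<i\leq4N$, and let
$b=H_j(4N)\geq F_j(i)$. By Proposition~\ref{levels}~(2), the system has a
solution modulo $\m^b$ with $P=\pi_N$ and $P'=\pi_b$. Suppose that an exact
solution agrees with it modulo $\m^i$. In this exact solution, $P$ and
$\lambda(P)$ are admissible by Lemma~\ref{admissible}. So $P'$ is admissible by
Proposition~\ref{levels}~(1), although $P'=(0,0)$. Hence the value of the Artin
function at $i$ exceeds~$b$.

To obtain a single polynomial, replace repeatedly two equations $G_1=G_2=0$ by
$G_1^2-x_1G_2^2=0$. By parity of orders, the exact solutions do not change.
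A solution modulo $\m^b$ remains one.
\end{proof}

\subsection{The decision problem}

We denote by $\mathrm{Solv}(\k)$ the following problem. The input is an integer
$n$ and a finite subset $S$ of $\Z[x_1,\dots,x_n,Y]$. The question is whether
$S$ has a solution in $\k\alg{\x}$, or equivalently in $\k[[\x]]$.

\begin{theorem}\label{thmAck}~
\begin{enumerate}
\item For every field $\k$ of characteristic zero, every problem in
\textsc{Ackermann} has a primitive recursive reduction to $\mathrm{Solv}(\k)$.
The restriction of $\mathrm{Solv}(\k)$ to $n=5$ is not elementary.
\item If $\k$ is algebraically closed or real closed, then $\mathrm{Solv}(\k)$
is Ackermann-complete. Its restriction to any fixed $n$ is primitive recursive.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{(1)} Let $\mathcal L\subseteq\N$ belong to \textsc{Ackermann}. Register
machines simulate Turing machines with an elementary loss of time. So
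$\mathcal L$ is decided by a deterministic register machine that stops on input
$u$ within $F_r(r)$ steps, where $r=r(u)\geq2$ is primitive recursive. A
configuration is a tuple of natural numbers, namely the state and the contents
of the registers. Let $I_u$ be the initial configuration. We may assume that
there is a single accepting configuration~$I_{\mathrm{acc}}$.

We describe one move by a Diophantine relation $\sigma(U,V)$. An increment, or
a test that finds a register empty, is given by linear equations. The decrement
of a nonempty register $U_p$ is given by linear equations and by $U_pW=1$. The
disjunction of these finitely many systems is expressed by all products of one
polynomial from each. If $V$ is the configuration following $U$, then
$\sigma(U,V)$ holds with $W\in\Q$. Conversely, if $U$ is a configuration and
the equations of $\sigma$ are satisfied in the field $\k$, then $V$ is the
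configuration following~$U$.

Let $n=r+3$. We regard $\sigma$ as a relation in $n-1$ variables, so that
$\sigma^*$ and $\rho_r$ are both relations in $n$ variables. Let $S_u$ be the
system of equations of
\begin{equation}\label{reduction}
\rho_r(\pi_{4^r},P)\quad\text{and}\quad\sigma^*(P,I_u,I_{\mathrm{acc}}).
\end{equation}
The map $u\mapsto(n,S_u)$ is primitive recursive.

If $u\in\mathcal L$, put $N=H_r(4^r)\geq F_r(r)$ and $P=\pi_N$. Then
\eqref{reduction} holds, by Proposition~\ref{levels}~(2) and by
Theorem~\ref{onestep}~(2) applied to the accepting run.

Conversely, in any solution of $S_u$ the pair $P$ is admissible, by
Proposition~\ref{levels}~(1). Theorem~\ref{onestep}~(1) gives a chain from
$I_u$ to $I_{\mathrm{acc}}$. Its reduction modulo $\m$ is a run of the machine.
So $u\in\mathcal L$.

For the last assertion, take a nonelementary problem decided in $F_3(r)$ steps,
with $r$ an elementary function of the input. In \eqref{reduction}, replace
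$\rho_r$ by the composition of $r$ copies of $\rho_2$. The reduction is now
elementary and uses five variables. The same proof applies, because
$H_2^{(r)}(4^r)\geq F_3(r)$.

\emph{(2)} Given $S$, choose $r$ as in Theorem~\ref{upper} and put
$b=F_{n+2}(r)$. Then $S$ is solvable if and only if it is solvable modulo
$\m^b$. The latter condition is a finite system of equations over $\Z$ in the
coefficients of the unknowns. Its solvability in $\k$ can be decided in
elementary time \cite{BPR}. The whole procedure is primitive recursive for
fixed $n$, and places $\mathrm{Solv}(\k)$ in \textsc{Ackermann}. Completeness
follows from~(1).
\end{proof}

\subsection{Two consequences}

The \emph{degree} of an algebraic power series is the total degree of its
irreducible equation in $\k[\x,Y]$.

\begin{coro}\label{corDegree}
There is no primitive recursive function $\Phi$ such that every solvable system
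$S$ with integer coefficients has a solution in $\k\alg{\x}$ whose entries have
degree at most $\Phi(S)$.
\end{coro}

\begin{proof}
A nonzero algebraic series $d$ divides the coefficient of $Y^0$ in its
equation, and this coefficient is a nonzero polynomial. So $\ord d$ is at most
the degree of $d$.

Take $\mathcal L$ in \textsc{Ackermann} but not primitive recursive, and
consider the systems $S_u$ above. In every solution of $S_u$, the unknown $d$
of $\sigma^*$ is nonzero, and its order is at least the length of the accepting
run, by Theorem~\ref{onestep}~(1). If $\Phi$ existed, we could decide whether
$u\in\mathcal L$ by running the machine for $\Phi(S_u)$ steps. Then
$\mathcal L$ would be primitive recursive.
\end{proof}

Let $\ov\Q$ be the field of algebraic numbers. Artin's strong approximation
theorem contains the following statement.

\begin{itemize}
\item[(A)] \emph{For every $n$ and every system $S$ in $n$ variables with
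integer coefficients, either $S$ has no solution in $\ov\Q[[\x]]/\m^b$ for some
$b$, or $S$ has a solution in $\ov\Q\alg{\x}$.}
\end{itemize}

Each alternative has finite certificates. For the first one, these are
Nullstellensatz identities. For the second one, a solution is defined and can
be checked at a finite stage of the construction of the Henselization
\cite{ALP}. Any coding of these certificates turns (A) into a $\Pi^0_2$
sentence of arithmetic.

\begin{coro}\label{corLogic}
The true sentence {\rm(A)} is not provable in $\mathsf{WKL}_0$. In particular
it is not provable in primitive recursive arithmetic.
\end{coro}

\begin{proof}
By theorems of Parsons and Friedman \cite[Section IX.3]{Simpson}, every
$\Pi^0_2$ sentence provable in $\mathsf{WKL}_0$ has a primitive recursive
witness function. The two alternatives in (A) exclude each other. Such a
function would therefore make $\mathrm{Solv}(\ov\Q)$ primitive recursive,
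contrary to Theorem~\ref{thmAck}.
\end{proof}

\small
\tableofcontents

\end{document}
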